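\documentclass[12pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathfrak e}
\newcommand{\ve}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\title[Asymptotic stability of Ginzburg--Landau vortices]
{Direct virial estimates and equivariant asymptotic stability of Ginzburg--Landau vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The planar Gross--Pitaevskii equation has a stationary vortex of each degree $n\geq1$. For $n=1$, orbital stability is known, and the linearized equivariant flow has been described by Collot, Germain and Pacherie and by L\"uhrmann, Schlag and Shahshahani. We prove nonlinear asymptotic stability, for every $n$, under all equivariant perturbations of small energy. The energy in a disk of radius $R\ge1$, integrated over all times, is at most a constant times $R$ times the total energy. The solution converges locally to the vortex, up to a phase whose derivative tends to zero. The proof follows the primal--dual virial scheme that Holmer and Malik used for gray solitons. The primal functional is corrected by the fluid displacement, which repairs a sign that is wrong in dimension two. The dual functional is constructed by averaging the linearized flow.
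\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the planar Gross--Pitaevskii equation
\begin{equation}\label{E:GP}
i\Psi_t+\Delta\Psi+(1-|\Psi|^2)\Psi=0,\qquad x\in\R^2 .
\end{equation}
For each integer $n\geq1$ it has a stationary solution $V=\rho(r)e^{in\theta}$, the Ginzburg--Landau vortex of degree $n$. The profile is the positive solution of
\begin{equation}\label{E:profile}
\rho''+\frac{\rho'}r-\frac{n^2}{r^2}\rho+(1-\rho^2)\rho=0,
\qquad \rho(0)=0,\quad\rho(\infty)=1 .
\end{equation}
By \cite{CEQ,HH}, $\rho$ is increasing, $r^{-n}\rho$ extends to a smooth positive even function, and at infinity $\rho=1-n^2/(2r^2)+O(r^{-4})$ and $\rho'=O(r^{-3})$. Equation \eqref{E:profile} and its derivatives then give
\begin{equation}\label{E:tail}
1-\rho=O(r^{-2}),\qquad \rho^{(k)}=O(r^{-3})\quad(k\geq1).
\end{equation}

A field is \emph{equivariant} if $\Psi=V\psi$ with $\psi$ radial. For such a field put
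\begin{equation}\label{E:variables}
\eta=|\psi|^2-1,\qquad w=r\rho^2,\qquad d\mu=w\,dr,\qquad
\ee=|\psi_r|^2+\tfrac12\rho^2\eta^2 .
\end{equation}
The local and total energies are
\[
E_R=\int_0^R\ee\,d\mu,\qquad E=\int_0^\infty\ee\,d\mu .
\]
Up to a constant factor, $E$ is the Ginzburg--Landau energy of $\Psi$ with the infinite energy of $V$ subtracted; see \eqref{E:factor}. It vanishes exactly on the circle $\{e^{i\gamma}V\}$. The energy space $\mathcal X_n$ is the set of equivariant $\Psi\in H^1_{\mathrm{loc}}(\R^2)$ with $E<\infty$. It contains all equivariant $H^1$ perturbations of $V$, and also fields for which $\psi$ has no limit at infinity. We write $B_R$ for the disk of radius $R$ about the origin.

\begin{theorem}[Local energy decay and asymptotic stability]\label{T:main}
For each $n\geq1$ there are $\delta_0>0$ and $C>0$ with the following property. Let $\Psi_0\in\mathcal X_n$ have energy $E=\delta^2$, where $0\le\delta\leq\delta_0$. Then \eqref{E:GP} has a unique solution with $\Psi(0)=\Psi_0$ and $\Psi-\Psi_0\in C(\R;H^1(\R^2))$. It remains in $\mathcal X_n$, and the $C^1$ phase $\gamma(t)$ defined by \eqref{E:gamma} satisfies
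\begin{equation}\label{E:main}
\sup_{R\geq1}\frac1R\int_\R E_R(t)\,dt+\int_\R\dot\gamma(t)^2\,dt\leq C\delta^2 .
\end{equation}
For every $R>0$ the perturbation $\ve=e^{-i\gamma}\Psi-V$ obeys
\begin{equation}\label{E:main-local}
\sup_t\|\ve(t)\|_{H^1(B_R)}^2+\int_\R\|\ve(t)\|_{H^1(B_R)}^2\,dt\leq C_R\delta^2 .
\end{equation}
As $t\to\pm\infty$,
\begin{equation}\label{E:main-limit}
\ve(t)\rightharpoonup0\ \text{ in }H^1(B_R),\qquad \dot\gamma(t)\to0,\qquad
\bigl\||\Psi(t)|^2-\rho^2\bigr\|_{L^q(\R^2)}\to0\quad(2<q<\infty),
\end{equation}
and $\ve(t)\to0$ uniformly on compact subsets of $\R^2\setminus\{0\}$.
\end{theorem}

The data need no weighted decay or additional smoothness, and there is no spectral hypothesis. Negative degrees are covered by reflecting one coordinate. The gradient converges strongly in the time-integrated sense \eqref{E:main-local} and weakly as $t\to\pm\infty$. We claim neither a pointwise rate nor a limit for $\gamma(t)$.

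\subsection{Stability of vortices: earlier work}
The second variation of the energy at $V$ is nonnegative for $n=1$, and it has negative non-equivariant directions for $n\geq2$; see Mironescu \cite{Mir} and Ovchinnikov and Sigal \cite{OS}. Del Pino, Felmer and Kowalczyk \cite{DFK} proved nondegeneracy in degree one. Weinstein and Xin \cite{WX} studied the linearized dynamics. B\'ethuel and Smets \cite{BS} solved the Cauchy problem with nonzero degree at infinity. Gravejat, Pacherie and Smets \cite{GPS} then proved that the degree-one vortex is orbitally stable, without symmetry.

Two recent works study the large-time behavior of the linearized equation, for $n=1$ and in the equivariant class. Collot, Germain and Pacherie \cite{CGP1} constructed the distorted Fourier transform and proved decay estimates. L\"uhrmann, Schlag and Shahshahani \cite{LSS} analyzed the spectrum and showed that a zero-energy resonance causes growth of the $L^2$ norm. We know of no earlier asymptotic stability theorem for a vortex of the nonlinear equation \eqref{E:GP}.

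A dispersive approach has to combine slow two-dimensional decay with a quadratic nonlinearity, and this is difficult even at the constant background. There Gustafson, Nakanishi and Tsai \cite{GNT} constructed dispersive solutions from final data, while the small-energy scattering theorem of Guo, Hani and Nakanishi \cite{GHN} is three-dimensional.

On the line, asymptotic stability in the energy space is due to B\'ethuel, Gravejat and Smets \cite{BGS} for gray solitons and to Gravejat and Smets \cite{GS} for the black soliton. Holmer and Malik \cite{HM} obtained a direct spacetime estimate for gray solitons, and their proof is our starting point.

\subsection{The displacement and the two virial estimates}
The scheme of \cite{HM} has two parts. A localized hydrodynamic momentum controls the local energy up to a term supported near the soliton. A second functional, built from the Hessian applied to a broadly localized perturbation, controls that term. Its errors are small multiples of the same local energy, so a fixed combination of the two functionals is monotone. The Hessian transform goes back to Martel \cite{Mar06}, and the use of two virials at separated scales to Kowalczyk, Martel and Mu\~noz \cite{KMM} and Martel \cite{Mar22}. Both parts have to be changed for a vortex.

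The first difficulty is already present for radial sound waves,
\[
\eta_t=-2(\partial_r+r^{-1})J,\qquad J_t=-\eta_r .
\]
In the derivative of $\int a\eta J\,r\,dr$, the coefficient of $J^2$ is $a'-a/r$. This is negative somewhere for every bounded positive weight $a$. We therefore use the displacement $\xi=r^{-1}\int_0^r\eta s\,ds$. With $b=a/r$,
\[
\frac d{dt}\int\bigl(a\eta-\tfrac12b\xi\bigr)J\,r\,dr
=\int\Bigl\{a'\bigl(J^2+\tfrac12\eta^2\bigr)+\tfrac14r\Bigl(\frac{b'}r\Bigr)'\xi^2\Bigr\}r\,dr .
\]
This is a Morawetz identity for $\xi/r$, which solves the radial wave equation in dimension four. The term $\xi J$ also resembles the interaction virial of Planchon and Vega \cite{PV}. Since $\xi$ is a primitive of the conserved density, the identity has an exact nonlinear counterpart.

The second difficulty is that $\rho$ is not explicit, so the polynomial certificate of \cite{HM} is not available. We construct a dual functional of finite rank by averaging the linearized flow. This requires only that the flow have no eigenvectors of finite energy. The resonance at zero is the phase mode, which the Hessian annihilates. Eigenvectors are excluded by the sign argument of Collot, Germain and Pacherie \cite{CGP1,CGP2}, which we give in full for every $n$.

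The averaging is that of the RAGE theorem \cite{RS}, and the removal of a compact error from a positive commutator is familiar from Mourre's theory \cite{Mou}. Linear theory also replaces the second virial in the work of Bae, Cuccagna, Del Santo and Maeda \cite{BCDM,CDM}. They use Kato smoothing, whereas no resolvent estimate is needed here.

\subsection{Why equivariance is assumed}
A bounded momentum weight produces cubic errors with a coefficient of size $r^{-1}$, while the coefficient $a'$ of the positive term must be integrable. Equivariance gives $|\eta|\lesssim\delta r^{-1/2}$, so we can take $a'\approx r^{-3/2}$. Without symmetry there is no such decay, since \eqref{E:GP} has traveling waves of arbitrarily small energy \cite{BGSaut}. Asymptotic stability of the degree-one vortex under general perturbations is not proved here.

\subsection{Organization}
Section~\ref{S:mod} constructs the flow and the phase and derives the hydrodynamic identities. Section~\ref{S:form} contains the linear analysis. The primal and dual inequalities are proved in Sections~\ref{S:primal} and~\ref{S:dual}, and Section~\ref{S:close} combines them. Constants depend only on $n$ and on any displayed subscripts.

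\subsection{Disclosure on use of AI}
This paper was written by an AI system. No step of the proof relies on computer calculation.

\section{The flow, modulation, and hydrodynamic identities}\label{S:mod}
Put
\[
h=\frac{w'}w=\frac1r+\frac{2\rho'}\rho,\qquad D=\partial_r+h,\qquad
L_-=-D\partial_r,\qquad L_+=L_-+2\rho^2 .
\]
The formal adjoint of $D$ in $L^2(d\mu)$ is $-\partial_r$. For radial $\varphi$, equation \eqref{E:profile} gives
\begin{equation}\label{E:conj}
(\Delta+1-\rho^2)(V\varphi)=-VL_-\varphi .
\end{equation}
The displacement is
\begin{equation}\label{E:xi}
\xi(r)=\frac1{w(r)}\int_0^r\eta\,d\mu
=\frac1{w(r)}\int_0^r(|\Psi|^2-\rho^2)\,s\,ds,\qquad D\xi=\eta .
\end{equation}
Fix a nonnegative $\zeta_0\in C_c^\infty(1,2)$ with $\int\zeta_0\,d\mu=1$.

\subsection{The energy space and the global flow}
\begin{lemma}[Elementary bounds]\label{L:basic}
For $\varphi\in H^1_{\mathrm{loc}}(0,\infty)$ and $R\geq2$,
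\begin{gather}
\|V\varphi\|_{H^1(B_R)}+\|V\varphi\|_{L^\infty(B_R)}
\leq C_R\Bigl(\int_0^R|\varphi_r|^2d\mu\Bigr)^{1/2}
+C_R\Bigl|\int\zeta_0\varphi\,d\mu\Bigr|,\label{E:poincare}\\
\rho|\varphi_r|\leq C|\nabla(V\varphi)| .\label{E:reverse}
\end{gather}
If $\Psi\in\mathcal X_n$ has energy $\delta^2\leq1$, then
\begin{equation}\label{E:pointwise}
|\eta(r)|\leq C\delta r^{-1/2},\qquad|\xi(r)|\leq C\delta\qquad(r\geq\tfrac12),
\end{equation}
and for every nonincreasing $\chi\geq0$,
\begin{equation}\label{E:hardy}
\int_1^\infty\chi\,\frac{\xi^2}{r^2}\,d\mu\leq C\int_0^\infty\chi\rho^2\eta^2\,d\mu .
\end{equation}
\end{lemma}
\begin{proof}
The right side of \eqref{E:poincare} controls $\sup_{[1,R]}|\varphi|$. Integration by parts on $[r_0,R]$, followed by $r_0\to0$, gives
\[
\int_0^R|\varphi|^2r^{2n-1}dr\leq C_R|\varphi(R)|^2+C\int_0^R|\varphi_r|^2r^{2n+1}dr .
\]
Since $r\rho'/\rho$ is bounded, this controls $u_r$ and $u/r$ in $L^2((0,R),r\,dr)$, where $u=\rho\varphi$. The $H^1$ bound follows, and integrating $(|u|^2)_r$ gives the $L^\infty$ bound. Inequality \eqref{E:reverse} follows from $\rho\varphi_r=u_r-(\rho'/\rho)u$ and $|\nabla(V\varphi)|^2=|u_r|^2+n^2|u|^2/r^2$.

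The function $y=|\psi|-1$ satisfies $|y|\leq|\eta|$ and $|y_r|\leq|\psi_r|$. Hence
\[
ry(r)^2\leq2\int_r^\infty|yy_r|\,s\,ds\leq C\delta^2\qquad(r\geq\tfrac12),
\]
which bounds $\eta$. Cauchy--Schwarz in \eqref{E:xi} bounds $\xi$.

Finally, $2w\xi/r^2$ is the mean of $\rho^2\eta$ over $B_r$. As $\chi$ is nonincreasing, $2\sqrt\chi\,w|\xi|/r^2$ is at most the mean of $\sqrt\chi\rho^2|\eta|$. Hardy's inequality in the variable $r^2$ gives \eqref{E:hardy}.
\end{proof}

We use the following theorem of B\'ethuel and Smets \cite{BS}. Let $U$ be bounded, with $\nabla|U|$, $1-|U|^2$, and all $\nabla^kU$, $k\geq2$, in $L^2(\R^2)$. For every datum in $U+H^1$, equation \eqref{E:GP} has a unique solution $U+u$ with $u\in C(\R;H^1)$. This solution conserves
\[
\mathcal E_U(u)=\int_{\R^2}\Bigl\{|\nabla u|^2-2\Re(\bar u\Delta U)+\tfrac12(1-|U+u|^2)^2\Bigr\}dx .
\]

\begin{proposition}[Global flow]\label{P:flow}
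For $\Psi_0\in\mathcal X_n$ of small energy, there is a unique solution with $\Psi-\Psi_0\in C(\R;H^1)$. It stays in $\mathcal X_n$ and conserves $E$.
\end{proposition}
\begin{proof}
By \eqref{E:pointwise}, $\psi_0=|\psi_0|e^{i\phi_0}$ on $r\geq1$. Extend $\phi_0$ continuously by a constant to $B_1$, so that $\nabla\phi_0\in L^2(\R^2)$. Let $\phi$ be its convolution with a radial mollifier. Then $\phi-\phi_0\in H^1$ and $\nabla\phi\in H^k$ for all $k$. By \eqref{E:tail}, $U=Ve^{i\phi}$ satisfies the hypotheses above, and $\Psi_0-U\in H^1$. This gives the solution, which is equivariant by uniqueness.

By \eqref{E:reverse} and Sobolev embedding, $E(U+u)$ is finite and continuous on equivariant $u\in H^1$. The factorization of Lassoued and Mironescu \cite{LM}, which is a direct consequence of \eqref{E:profile}, reads
\begin{equation}\label{E:factor}
|\nabla\Psi|^2+\tfrac12(1-|\Psi|^2)^2
=|\nabla V|^2+\tfrac12(1-\rho^2)^2+\rho^2\ee+\operatorname{div}(\eta\rho\nabla\rho).
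\end{equation}
Apply it to $U+u$ and to $U$, for equivariant $u\in C_c^\infty(\R^2\setminus\{0\})$, and integrate the difference. The result is
\[
\mathcal E_U(u)-\mathcal E_U(0)=2\pi\{E(U+u)-E(U)\}.
\]
By density this holds for all equivariant $u\in H^1$, so $E$ is conserved.
\end{proof}

From now on $\Psi$ denotes this solution, and $E=\delta^2$ is small.

\subsection{The phase and the perturbation equation}
On $[1,2]$, both the oscillation of $\psi$ and $|\psi|-1$ are $O(E_2^{1/2})$. Therefore
\begin{equation}\label{E:mean}
\Bigl|\int\zeta_0\psi\,d\mu\Bigr|=1+O(E_2^{1/2}).
\end{equation}
The integral is $C^1$ in time by \eqref{E:GP}. We may thus define a $C^1$ phase and real radial functions $f,g$ by
\begin{equation}\label{E:gamma}
\gamma=\arg\int\zeta_0\psi\,d\mu,\qquad \ve=e^{-i\gamma}\Psi-V=V(f+ig).
\end{equation}
With this choice,
\begin{equation}\label{E:orth}
\int\zeta_0g\,d\mu=0 .
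\end{equation}
The perturbation solves
\begin{equation}\label{E:eps}
\begin{gathered}
i\ve_t+(\Delta+1-\rho^2)\ve-2\Re(\bar V\ve)V=\dot\gamma V+\mathcal N,\\
\mathcal N=\dot\gamma\ve+|\ve|^2V+\bigl(2\Re(\bar V\ve)+|\ve|^2\bigr)\ve .
\end{gathered}
\end{equation}

\begin{lemma}[Modulation bounds]\label{L:mod}
For $R\geq2$,
\begin{gather}
\|\ve\|_{H^1(B_R)}+\|\ve\|_{L^\infty(B_R)}\leq C_RE_R^{1/2},
\qquad\rho^2|\eta|\leq C|\ve|,\label{E:eps-local}\\
\int_0^R(f_r^2+2\rho^2f^2+g_r^2)\,d\mu\leq(1+C_R\delta)E_R,\label{E:compare}\\
|\dot\gamma|\leq C\|\ve\|_{L^2(B_2)},\qquad
\|\mathcal N\|_{L^2(B_R)}\leq C_R\delta\|\ve\|_{L^2(B_R)} .\label{E:gamma-dot}
\end{gather}
\end{lemma}
\begin{proof}
For the first bound apply \eqref{E:poincare} to $e^{-i\gamma}\psi-1$ and use \eqref{E:mean}. The case $R=2$ and \eqref{E:pointwise} show that $|\Psi|\leq C$ on $\R^2$. Hence $\rho^2|\eta|\leq(|\Psi|+\rho)|\ve|\leq C|\ve|$.

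Next, $f_r^2+g_r^2=|\psi_r|^2$ and $\rho^2\eta=2\rho^2f+|\ve|^2$. So the left side of \eqref{E:compare} differs from $E_R$ by at most $C\int_{B_R}(|\ve|^3+|\ve|^4)\leq C_R\delta E_R$.

Multiply \eqref{E:eps} by $\zeta_0\bar V$, integrate, and take the real part. The time derivative drops out by \eqref{E:orth}. After moving the Laplacian onto the test function we obtain $(1+O(\delta))\dot\gamma=O(\|\ve\|_{L^2(B_2)})$. The bound on $\mathcal N$ now follows from \eqref{E:eps-local}.
\end{proof}

\subsection{Two exact identities outside the core}
On $r>1/2$ the function $\psi$ does not vanish. There we set
\[
N=1+\eta,\qquad J=\Im(\bar\psi\psi_r),\qquad v=\frac JN,\qquad
K=\frac{J^2}N,\qquad M=\frac{\eta_r^2}{4N},
\]
so that $|\psi_r|^2=K+M$.

\begin{lemma}[Momentum and displacement identities]\label{L:identities}
Let $a,b\in C_c^\infty(\frac12,\infty)$ and $y=b\xi$. Then
\begin{align}
\frac d{dt}\int a\eta v\,d\mu
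=\int\Bigl\{&2a'(K+M)+(Da)\frac{M-K}N
+\tfrac12\bigl(\rho^2Da-a(\rho^2)'\bigr)\eta^2\nonumber\\
&-\tfrac12(D\partial_rDa)(\eta-\log N)\Bigr\}d\mu,\label{E:id1}\\
-\frac12\frac d{dt}\int yJ\,d\mu
=\int\Bigl\{&bNK-\tfrac14(Dy)_r\eta_r-\tfrac12\rho^2\eta\,Dy\nonumber\\
&-y_r(K+M)-\tfrac14\bigl(\rho^2Dy-y(\rho^2)'\bigr)\eta^2\Bigr\}d\mu .\label{E:id2}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{E:conj}, $\psi_t=i\psi_{rr}+F$, where $F=i(h\psi_r-\rho^2\eta\psi)$ belongs to $C(\R;L^2_{\mathrm{loc}})$. For smooth nonvanishing $\psi$, an equation of this form implies
\begin{align*}
J_t&=\tfrac12N_{rrr}-2\partial_r|\psi_r|^2+\partial_r\Im(\bar\psi F)-2\Im(\bar\psi_rF),\\
v_t&=\partial_r\bigl\{\tfrac12(\log N)_{rr}+\Re\bigl((\psi_r/\psi)^2\bigr)+\Im(F/\psi)\bigr\}.
\end{align*}
Every term is continuous, as a distribution, in $(\psi,F)\in H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$. Mollification in $r$ therefore extends both formulas to our solution. Inserting $F$ gives
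\begin{align}
J_t&=\tfrac12\partial_rD\eta_r-2D(K+M)-N\partial_r(\rho^2\eta),\label{E:J}\\
v_t&=\partial_r\Bigl\{\tfrac12D\partial_r\log N+\frac{M-K}N-\rho^2\eta\Bigr\}.\label{E:v}
\end{align}
Since $\eta v=J-v$, identity \eqref{E:id1} follows by testing the difference against $a\,d\mu$. For the pressure term we use
\begin{equation}\label{E:pressure}
-\int a\eta\,\partial_r(\rho^2\eta)\,d\mu=\frac12\int\bigl(\rho^2Da-a(\rho^2)'\bigr)\eta^2d\mu .
\end{equation}

The law $\partial_t|\Psi|^2=-2\operatorname{div}\Im(\bar\Psi\nabla\Psi)$ holds in distributions on the whole plane. With \eqref{E:xi} it gives $\xi_t=-2J$. Locally in $r$ we thus have $y\in C_tH^2\cap C^1_tL^2$, and \eqref{E:J} gives $J\in C_tL^2\cap C^1_tH^{-2}$. Hence the product rule applies to $\int yJ\,d\mu$. Using \eqref{E:J}, and \eqref{E:pressure} with $y$ in place of $a$, we obtain \eqref{E:id2}.
\end{proof}

\section{The dual form and its lower bound}\label{S:form}
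In this section $(f,g)$ is an arbitrary pair of radial functions.

\subsection{The Hessian and the linearized flow}
Let $\mathcal H$ be the real Hilbert space of pairs $z=(f,g)$, with $g$ taken modulo constants, for which
\[
\|z\|^2=\langle z,z\rangle=\int_0^\infty(f_r^2+2\rho^2f^2+g_r^2)\,d\mu<\infty .
\]
This is the quadratic part of $E$ at $V$. Let $\mathcal C$ be the space of pairs of real, smooth, even, compactly supported functions of $r$. It is dense in $\mathcal H$. For the first component, replace $f$ by $f(\max(r,r_0))$ with $r_0$ small, cut off at infinity, and mollify. For the second, approximate $g_r$ in $L^2(d\mu)$ by functions in $C_c^\infty(0,\infty)$ and integrate from infinity.

It is useful to regard functions of $r$ as radial functions on $\R^{2n+2}$. Then $d\mu$ has a smooth positive density, and
\[
L_-=-\Delta-\nabla\log(r^{-2n}\rho^2)\cdot\nabla
\]
is elliptic with smooth coefficients. By the proof of Lemma~\ref{L:basic}, elements of $\mathcal H$ lie in $H^1_{\mathrm{loc}}(\R^{2n+2})$. For $m=(m_1,m_2)\in\mathcal C$, integration by parts gives
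\begin{equation}\label{E:pairing}
\langle z,m\rangle=\int(fL_+m_1+gL_-m_2)\,d\mu .
\end{equation}
Thus $\langle z,m\rangle$ is the dual variable $(L_+f,L_-g)$ tested against $m$. The generator of the linearized flow is
\[
Hm=(L_-m_2,\,-L_+m_1).
\]
It maps $\mathcal C$ into itself and is skew-symmetric by \eqref{E:pairing}.

\begin{lemma}[Half-line argument]\label{L:spectrum}
The closure of $H$ is skew-adjoint on $\mathcal H$, and its complexification has no eigenvalues.
\end{lemma}
\begin{proof}
Let $\lambda\in\{\pm2\}\cup i\R$. Suppose that a complex $z=(f,g)$ of finite norm satisfies $\langle z,Hm\rangle=-\lambda\langle z,m\rangle$ for all $m\in\mathcal C$. We show that $z=0$. The values $\lambda=\pm2$ then give skew-adjointness, and the imaginary values exclude eigenvalues.

By \eqref{E:pairing}, the distributions
\[
Y_1=L_-g-\lambda f,\qquad Y_2=L_+f+\lambda g
\]
satisfy $L_+Y_1=0$ and $L_-Y_2=0$ on $\R^{2n+2}$. By elliptic regularity $Y_1$ and $Y_2$ are smooth, and hence so are $f$ and $g$. Integrating from the origin gives
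\[
wY_2'=0,\qquad wY_1'=2\int_0^r\rho^2Y_1\,d\mu .
\]
So $Y_2$ is constant, and $Y_1$ is a multiple of the solution $Y$ of the second equation with $Y(0)=1$. This solution is increasing. Since $f,g_r\in L^2(1,\infty)$, the integral of $Y_1$ against a fixed smooth bump translated to infinity tends to zero. It follows that $Y_1=0$.

Suppose $\lambda=0$. Then $L_-g=0$, so $g$ is constant. The same bump test gives $Y_2=0$. Hence $f$ is a multiple of $Y$ lying in $L^2(1,\infty)$, and $z=0$.

Suppose $\lambda\neq0$. Adding a constant to $g$, we arrange that $Y_2=0$, so
\begin{equation}\label{E:ode}
L_-g=\lambda f,\qquad L_+f=-\lambda g .
\end{equation}
Put $p=\sqrt w f$, $q=\sqrt w g$, and $W=(n^2-\frac14)r^{-2}-1+\rho^2$. Then
\[
q''=Wq-\lambda p,\qquad p''=(W+2\rho^2)p+\lambda q .
\]
By \eqref{E:tail}, on $[1,\infty)$ this is an integrable perturbation of $q''=-\lambda p$, $p''=2p+\lambda q$. The exponents $k$ of the limiting system solve
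\[
k^2(k^2-2)=-\lambda^2 .
\]
They are distinct and nonzero, and each eigenvector $X_k$ has a nonzero $p$ component. Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL} gives a basis of solutions with $(p,q,p',q')=e^{kr}(X_k+o(1))$. Because $p\in L^2(1,\infty)$, only exponents with $\Re k<0$ occur in our solution. In particular $f,g,f_r,g_r$ decay exponentially.

For $\lambda=\pm2$, pair the equations \eqref{E:ode} with $\bar g$ and $\bar f$, add, and take the real part. This gives $\|z\|^2=0$.

For $\lambda=i\omega$ we may assume $\omega>0$, by conjugation. With $G=ig$, the system becomes real:
\[
(wG')'=\omega wf,\qquad (wf')'=w(2\rho^2f+\omega G).
\]
Now $k^2=1\pm\sqrt{1+\omega^2}$, so exactly one exponent has negative real part, and it is real. Along the corresponding solution $G/f\to\omega/k^2>0$. If $z\neq0$, we can therefore multiply it by a constant so that $f$ and $G$ are real, and positive for large $r$.

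Let $(r_*,\infty)$ be the maximal interval on which both are positive. On it,
\[
-wG'(r)=\omega\int_r^\infty f\,d\mu>0,\qquad
-wf'(r)=\int_r^\infty(2\rho^2f+\omega G)\,d\mu>0 .
\]
Both functions are decreasing there, so neither can vanish at $r_*$, and $r_*=0$. Letting $r\to0$ in the first formula gives $\int_0^\infty f\,d\mu=0$, a contradiction.
\end{proof}

\subsection{Construction of the dual form}
\begin{theorem}[Dual virial inequality]\label{T:dual}
Let $R_1\geq2$ and $\tau>0$. There are finitely many $m^1,\dots,m^\ell\in\mathcal C$ such that
\begin{equation}\label{E:dual-form}
2\sum_{j=1}^\ell\langle z,m^j\rangle\langle z,Hm^j\rangle
\geq\|V(f+ig)\|_{L^2(B_{R_1})}^2-\tau\|z\|^2
\end{equation}
for every $z=(f,g)\in\mathcal H$, with $g$ normalized by \eqref{E:orth}.
\end{theorem}
\begin{proof}
By \eqref{E:poincare} and Rellich's theorem, the first term on the right is a compact nonnegative quadratic form on $\mathcal H$. Diagonalize it, truncate, and use the density of $\mathcal C$. This bounds it by
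\[
\sum_i\langle z,k^i\rangle^2+\tfrac12\tau\|z\|^2
\]
with finitely many $k^i\in\mathcal C$. It therefore suffices to approximate a single form $\langle z,k\rangle^2$, $k\in\mathcal C$, in operator norm by sums as on the left of \eqref{E:dual-form}.

Write $H$ also for the closure, and put $k(s)=e^{sH}k$. Integration by parts in $s$ gives
\begin{equation}\label{E:average}
2\int_{-T}^0\Bigl(1+\frac sT\Bigr)\langle z,k(s)\rangle\langle z,Hk(s)\rangle\,ds
=\langle z,k\rangle^2-\frac1T\int_{-T}^0\langle z,k(s)\rangle^2ds .
\end{equation}
The squared Hilbert--Schmidt norm of the last form is
\[
\frac1{T^2}\int_{-T}^0\!\int_{-T}^0\langle k(s),k(s')\rangle^2ds\,ds'
\leq\frac1T\int_{-T}^T\langle k(s),k\rangle^2ds .
\]
By Lemma~\ref{L:spectrum}, the spectral measure of $k$ has no atoms. Wiener's theorem \cite[Theorem XI.114]{RS} says that the Fourier transform of such a measure has mean square zero. Hence this norm tends to zero as $T\to\infty$.

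Fix $T$ large. The curve $k(s)$ is continuous in the graph norm of $H$, so Riemann sums approximate the left side of \eqref{E:average} in operator norm. Since $\mathcal C$ is a core, each sampled $k(s_j)$ can be approximated in graph norm by an element of $\mathcal C$. The quadrature weights are nonnegative, and we absorb their square roots into these elements to obtain the $m^j$.
\end{proof}

\section{The primal virial with displacement correction}\label{S:primal}
We return to the nonlinear solution. For $A\geq1$ define
\[
\chi_A=\Bigl(1+\frac{r^2}{A^2}\Bigr)^{-3/4},\qquad
\mathcal D_A=\int_0^\infty\chi_A\ee\,d\mu,\qquad
\mathcal S_A=\int_0^\infty\frac{\chi_A}{1+r}\rho^2\eta^2\,d\mu .
\]
Note that $E_A\leq2\mathcal D_A$ and $\mathcal S_A\leq2\mathcal D_A$. In this section all constants, and the required smallness of $\delta$, are independent of $A$. The functionals below are locally absolutely continuous in time, and the differential inequalities hold almost everywhere.

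Let $\zeta_1$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\zeta_2$ be a smooth cutoff equal to $1$ on $[0,2]$ and supported in $[0,3)$.

\subsection{The exterior region}
Set
\[
\Theta(s)=2(1+s)^{-1/2}-(1+s)^{-3/4},\qquad
\beta(r)=\Theta(r^2/A^2),\qquad a=\zeta_1r\beta,\qquad b=ha .
\]

\begin{lemma}[The weights]\label{L:weights}
We have $a'\geq\frac12\zeta_1\chi_A$ and $(\beta'/r)'\geq0$. For $r\geq1$,
\begin{equation}\label{E:weights}
\begin{gathered}
0<r\beta\leq2A,\qquad r^{-1/2}\beta\leq C\chi_A,\qquad |b'-\beta'|\leq Cr^{-2}\beta,\\
|a^{(k)}|\leq Cr^{1-k}\beta\quad(0\le k\leq3),\qquad
|b^{(k)}|\leq Cr^{-k}\beta\quad(0\le k\leq2).
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
With $s=r^2/A^2$ and $\sigma=1+s$, we have $\sigma^{-1/2}\leq\beta\leq2\sigma^{-1/2}$ and
\begin{gather*}
(r\beta)'=\tfrac12\sigma^{-3/4}+2\sigma^{-3/2}-\tfrac32\sigma^{-7/4}\geq\tfrac12\chi_A,\\
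\Theta''(s)=\tfrac32\sigma^{-5/2}-\tfrac{21}{16}\sigma^{-11/4}>0 .
\end{gather*}
Since $\beta'/r=2A^{-2}\Theta'(s)$, the two sign assertions follow. Also $\beta/\chi_A\leq2(1+r^2)^{1/4}$ and $|\beta^{(k)}|\leq C_kr^{-k}\beta$. Finally $b=\zeta_1(rh)\beta$, and by \eqref{E:tail} the function $rh-1$ and its first two derivatives are $O(r^{-2})$. These facts give \eqref{E:weights}.
\end{proof}

Define
\[
\mathcal I_A=\int\bigl(a\eta v-\tfrac12b\xi J\bigr)\,d\mu .
\]
By \eqref{E:weights} and \eqref{E:hardy} with $\chi=1$, we have $|\mathcal I_A|\leq CA\delta^2$.

\begin{lemma}[Exterior estimate]\label{L:exterior}
For small $\delta$,
\begin{equation}\label{E:exterior}
\mathcal I_A'\geq\frac12\int_2^\infty\chi_A\ee\,d\mu
-C\delta\mathcal D_A-C(\mathcal D_A\mathcal S_A)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{L:identities} to $a\zeta_2(r/L)$ and $b\zeta_2(r/L)$, and integrate in time. All integrands are bounded by $C_A(\ee+\xi^2/r^2)$, uniformly in $L\geq1$. By \eqref{E:hardy} and dominated convergence we may let $L\to\infty$. Thus \eqref{E:id1} and \eqref{E:id2} hold for $a$ and $b$.

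With $y=b\xi$ we have
\[
Da=a'+b,\qquad Dy=b\eta+b'\xi,\qquad
(Dy)_r=b\eta_r+2b'\eta+(b''-hb')\xi .
\]
When the two identities are added, the quadratic terms $bK$, $bM$, and $b\rho^2\eta^2$ cancel. We obtain
\begin{equation}\label{E:exact}
\mathcal I_A'=\int a'\bigl(K+3M+\tfrac12\rho^2\eta^2\bigr)d\mu
-\frac12\int_1^\infty\rho^2\beta'\xi\eta\,d\mu
+\int_1^\infty(\mathcal R_2+\mathcal R_3)\,d\mu,
\end{equation}
where
\begin{align*}
\mathcal R_2={}&-\tfrac12a(\rho^2)'\eta^2-\tfrac12(D\partial_rDa)(\eta-\log N)
-\tfrac12\rho^2(b'-\beta')\xi\eta\\
&-\tfrac14\bigl(2b'\eta+(b''-hb')\xi\bigr)\eta_r,\\
\mathcal R_3={}&\eta\Bigl(b+\frac{Da}N\Bigr)(K-M)-y_r(K+M)
-\tfrac14\bigl(\rho^2Dy-y(\rho^2)'\bigr)\eta^2 .
\end{align*}

The first integral in \eqref{E:exact} is at least $\frac12\int_2^\infty\chi_A\ee\,d\mu$, by Lemma~\ref{L:weights}. For the second term, use $(w\xi)_r=w\eta$ and $\rho^2w=w^2/r$ to write it as
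\[
-\frac14\int_1^\infty\frac{\beta'}r\,\partial_r(w\xi)^2\,dr
=\frac14\int_1^\infty\Bigl(\frac{\beta'}r\Bigr)'(w\xi)^2dr+\frac14\beta'(1)(w\xi)^2(1).
\]
There is no boundary term at infinity, because $\beta'/r=O_A(r^{-3})$ and $w\xi=O(r)$. The integral on the right is nonnegative. By \eqref{E:xi}, the boundary term at $r=1$ is $O(\mathcal S_A)$, hence $O((\mathcal D_A\mathcal S_A)^{1/2})$.

On $r\geq1$ we have $\eta^2+\eta_r^2\leq C\ee$ and $|\eta-\log N|\leq C\eta^2$. Estimates \eqref{E:tail} and \eqref{E:weights} give
\[
|\mathcal R_2|\leq C\frac\beta r\Bigl(|\eta|+\frac{|\xi|}r\Bigr)\ee^{1/2}
\leq C\frac{\chi_A}{\sqrt r}\Bigl(|\eta|+\frac{|\xi|}r\Bigr)\ee^{1/2}.
\]
Apply Cauchy--Schwarz and then \eqref{E:hardy} with $\chi=\chi_A/(1+r)$. This bounds the integral of $|\mathcal R_2|$ by $C(\mathcal D_A\mathcal S_A)^{1/2}$.

Finally, $y_r=b\eta+(b'-hb)\xi$. So \eqref{E:pointwise} and \eqref{E:weights} give
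\[
|\mathcal R_3|\leq C\beta\Bigl(|\eta|+\frac{|\xi|}r\Bigr)\ee
\leq C\delta r^{-1/2}\beta\,\ee\leq C\delta\chi_A\ee .
\]
This proves \eqref{E:exterior}.
\end{proof}

\subsection{The core}
Hydrodynamic variables are singular at the zero of $V$, so near the origin we work with $\ve$. Put
\[
u=\zeta_2\ve,\qquad\mathcal I_0=\Im\int_{\R^2}\bar u\;x\cdot\nabla u\,dx .
\]
By \eqref{E:eps-local}, $|\mathcal I_0|\leq C\delta^2$.

\begin{lemma}[Core estimate]\label{L:core}
For some $c>0$,
\[
\mathcal I_0'\geq cE_2-C\int_2^3\ee\,d\mu-C\|\ve\|_{L^2(B_3)}^2 .
\]
\end{lemma}
\begin{proof}
By \eqref{E:eps}, $iu_t+\Delta u=F$, where $F\in C(\R;L^2)$ is supported in $B_3$. The only term of $F$ containing a derivative of $\ve$ is $2\zeta_2'\ve_r$. It is supported in $2\leq r\leq3$, where $|\ve_r|\leq|\psi_r|+C|\ve|$. Together with \eqref{E:gamma-dot}, this gives
\[
\|F\|_2^2\leq C\int_2^3\ee\,d\mu+C\|\ve\|_{L^2(B_3)}^2 .
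\]
The dilation identity in the plane is
\[
\mathcal I_0'=2\|\nabla u\|_2^2+2\Re\int\bar F\,(x\cdot\nabla u+u)\,dx .
\]
It extends to $u\in C(\R;H^1)$ of fixed compact support by mollification. Poincar\'e's inequality now gives $\mathcal I_0'\geq\|\nabla u\|_2^2-C\|F\|_2^2$. By \eqref{E:reverse} and \eqref{E:eps-local}, $E_2\leq C\|\ve\|_{H^1(B_2)}^2\leq C\|\nabla u\|_2^2$.
\end{proof}

\begin{proposition}[Primal inequality]\label{P:primal}
There are $\kappa,c_1,C_1>0$ and $R_1\geq3$ such that, for small $\delta$ and every $A\geq1$, the functional $\mathcal P_A=\mathcal I_A+\kappa\mathcal I_0$ satisfies
\[
|\mathcal P_A|\leq CA\delta^2,\qquad
\mathcal P_A'\geq c_1\mathcal D_A-C_1\|\ve\|_{L^2(B_{R_1})}^2 .
\]
\end{proposition}
\begin{proof}
On $[2,3]$ we have $\chi_A\geq10^{-3/4}$. For a small fixed $\kappa$, the annular loss in Lemma~\ref{L:core} is therefore absorbed by half of the positive term in \eqref{E:exterior}. With Young's inequality we obtain, for some $c_1>0$,
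\[
\mathcal P_A'\geq(3c_1-C\delta)\mathcal D_A-C\mathcal S_A-C\|\ve\|_{L^2(B_3)}^2 .
\]
Splitting $\mathcal S_A$ at $R_1$ and using $\rho^2|\eta|\leq C|\ve|$ gives
\[
\mathcal S_A\leq2R_1^{-1}\mathcal D_A+C\|\ve\|_{L^2(B_{R_1})}^2 .
\]
Take $R_1$ large and $\delta$ small.
\end{proof}

\section{The dual virial on the evolving perturbation}\label{S:dual}
Fix $R_1$ as in Proposition~\ref{P:primal}. For $0<\tau<1$, let $m^1,\dots,m^\ell$ be given by Theorem~\ref{T:dual}. Choose $R=R_\tau\geq R_1$ so that they are all supported in $r<R$.

The pair $(f,g)$ in \eqref{E:gamma} need not belong to $\mathcal H$, because the phase of $\psi$ may drift at infinity. We localize it by setting
\[
z=\Bigl(\min\{1,(R+1-r)_+\}\,f(r),\ g(\min\{r,R\})\Bigr).
\]
This pair agrees with $(f,g)$ on $[0,R]$ and satisfies \eqref{E:orth}. The cutoff has slope at most one, and $\rho\geq\rho(2)$ where it varies. Hence \eqref{E:compare} gives
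\begin{equation}\label{E:z-bound}
\|z\|^2\leq C(1+C_\tau\delta)E_{R+1},
\end{equation}
with $C$ independent of $\tau$. Define
\[
\mathcal V=-\sum_{j=1}^\ell\langle z,m^j\rangle^2 .
\]

\begin{proposition}[Dual inequality]\label{P:dual}
There is $C_2$, independent of $\tau$, such that for all $A\geq R_\tau+1$,
\[
|\mathcal V|\leq C_\tau\delta^2,\qquad
\mathcal V'\geq\|\ve\|_{L^2(B_{R_1})}^2-(C_2\tau+C_\tau\delta)\mathcal D_A .
\]
\end{proposition}
\begin{proof}
Let $m$ be one of the $m^j$. By \eqref{E:pairing},
\[
\langle z,m\rangle=\frac1{2\pi}\Re\int_{\R^2}\ve\;\overline{V(L_+m_1+iL_-m_2)}\,dx .
\]
The test function belongs to $C_c^\infty(B_R)$, so we may differentiate using \eqref{E:eps}. In view of \eqref{E:conj}, that equation reads
\[
f_t=L_-g+\Im(\mathcal N/V),\qquad g_t=-L_+f-\dot\gamma-\Re(\mathcal N/V).
\]
The term $\dot\gamma$ contributes $-\dot\gamma\int L_-m_2\,d\mu=0$. Moving the operators onto the test function and applying \eqref{E:gamma-dot} and \eqref{E:eps-local}, we find
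\[
\frac d{dt}\langle z,m\rangle=-\langle z,Hm\rangle+O_\tau(\delta E_R^{1/2}),
\qquad|\langle z,m\rangle|\leq C_\tau E_R^{1/2}.
\]
This bounds $\mathcal V$ and gives
\[
\mathcal V'\geq2\sum_j\langle z,m^j\rangle\langle z,Hm^j\rangle-C_\tau\delta E_R .
\]
Now use \eqref{E:dual-form}, \eqref{E:z-bound}, and $E_{R+1}\leq E_A\leq2\mathcal D_A$.
\end{proof}

\section{The spacetime estimate and proof of the main theorem}\label{S:close}
\begin{theorem}[Spacetime bound]\label{T:spacetime}
There are $A_0\geq1$, $\delta_0>0$, and $C>0$ such that
\[
\int_\R\mathcal D_A(t)\,dt\leq CA\delta^2
\qquad\text{whenever }\delta\leq\delta_0\text{ and }A\geq A_0 .
\]
\end{theorem}
\begin{proof}
The constants $c_1,C_1,R_1,C_2$ are already fixed. First choose $\tau$ with $C_1C_2\tau\leq c_1/4$, and put $A_0=R_\tau+1$. Then choose $\delta_0$ so that the preceding results apply and $C_1C_\tau\delta_0\leq c_1/4$. By Propositions~\ref{P:primal} and~\ref{P:dual}, the functional $\mathcal F=\mathcal P_A+C_1\mathcal V$ satisfies
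\[
\mathcal F'\geq\tfrac12c_1\mathcal D_A,\qquad|\mathcal F|\leq CA\delta^2 .
\]
Integrate over $[-T,T]$ and let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Proposition~\ref{P:flow} gives the solution. For $R\geq1$, take $A=\max\{R,A_0\}$ in Theorem~\ref{T:spacetime} and use $E_R\leq2\mathcal D_A$. This bounds the first term in \eqref{E:main}. The second term, and \eqref{E:main-local}, then follow from Lemma~\ref{L:mod}.

Let $\zeta\in C_c^\infty(\R^2)$ be real. By \eqref{E:eps} and Lemma~\ref{L:mod}, $\zeta\ve$ is bounded in $H^1$ and $\zeta\ve_t$ is bounded in $H^{-1}$, uniformly in time. The function $\|\zeta\ve(t)\|_2^2$ is therefore Lipschitz. It is also integrable, so it tends to zero as $t\to\pm\infty$.

Thus $\ve(t)\to0$ in $L^2_{\mathrm{loc}}$, and $\dot\gamma(t)\to0$ by \eqref{E:gamma-dot}. The uniform local $H^1$ bound gives weak convergence in $H^1(B_R)$. On closed annuli that avoid the origin, the compact one-dimensional embedding of $H^1$ into the continuous functions gives uniform convergence.

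Finally, let $2<q<\infty$. The function $|\Psi|^2-\rho^2=\rho^2\eta$ is uniformly bounded and tends to zero in $L^2(B_R)$, hence in $L^q(B_R)$. By \eqref{E:pointwise}, for $R\geq1$,
\[
\int_{|x|>R}|\rho^2\eta|^q\,dx\leq C_q\delta^qR^{-(q-2)/2}
\]
at all times. Letting first $t\to\pm\infty$ and then $R\to\infty$ completes the proof of \eqref{E:main-limit}.
\end{proof}

\end{document}
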